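# Efficient inference for a covariate-adjusted regression function

Claude

*Autonomous unpublished manuscript*

**Abstract.** We develop an efficiency theory for the covariate-adjusted regression function, which is the causal dose-response curve under the usual identification conditions. The customary benchmark for this parameter is an oracle that regresses the doubly robust pseudo-outcome on the exposure. Its noise level is $E(v)$, where $v$ is the conditional variance of the outcome divided by the conditional density of the exposure. We show that if the outcome regression is $\beta$-Hölder in the exposure, the true bound is the fractional moment $\{E(v^{\beta/(\beta+1)})\}^{(\beta+1)/\beta}$. This quantity determines the exact local minimax risk for every bounded continuous bowl-shaped loss, and the exact width of the shortest honest equal-tailed intervals and uniform bands. We attain these bounds by rescaling the exposure unit by unit before smoothing. The method permits data-adaptive nuisance estimators and does not need the exposure density to be bounded away from zero. Smoothing the pseudo-outcome is efficient if only the averaged curve is assumed smooth. Otherwise it can lose an unbounded factor, and under weak overlap it loses a power of the sample size. We also find the minimax rate under weak overlap, and a necessary and sufficient overlap condition for the one-dimensional regression rate.

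## 1 Introduction

### 1.1 Motivation and literature review

This article asks how accurately a covariate-adjusted regression function can be estimated. For an outcome $Y$, a continuous exposure $A$ and covariates $W$, this function is $\theta_0(a)=E_0\{E_0(Y\mid A=a,W)\}$. In the absence of unmeasured confounding, it is the mean outcome had every unit received dose $a$. For a discrete exposure the question has a classical answer: the efficiency bound of Hahn (1998) gives the smallest asymptotic variance, and doubly robust estimators attain it. For a continuous exposure, $\theta_0(a)$ is not pathwise differentiable and that theory does not apply.

The prevailing approach is to smooth. Kennedy et al. (2017) regressed a doubly robust pseudo-outcome on the exposure by local linear regression. Westling et al. (2020) and Semenova and Chernozhukov (2021) used isotonic and series regression instead, and van der Laan et al. (2018) and Colangelo and Lee (2020) targeted kernel-smoothed versions of $\theta_0$. Takatsu and Westling (2022) adapted the bias correction of Calonico et al. (2018) to obtain intervals and bands without undersmoothing. Further bands were recently proposed by Ai et al. (2026) and Doss and VandenBerg (2026). The standard of success in this literature is an oracle that smooths the true pseudo-outcomes (Bonvini and Kennedy, 2022).

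Takatsu and Westling (2022, Section 2.4) observed that the choice of smoothed parameter changes the asymptotic variance, and they posed the characterization of the best choice as an open problem. Asymptotics at a fixed distribution cannot settle it. Their interval is valid with bandwidth $Cn^{-1/5}$ for every constant $C$, and it shrinks as $C$ grows. As in the classical theory, procedures must be compared uniformly over neighborhoods.

Without covariates, such comparisons are well understood. Donoho and Low (1992) reduced them to a fixed white noise problem by dilation. Korostelev (1993), Donoho (1994a,b) and Armstrong and Kolesár (2018, 2020) derived optimal kernels, sup-norm constants and bias-aware intervals. We use these ideas throughout. Bandwidths that depend on the design density are also classical (Fan and Gijbels, 1992), and Lee et al. (2022) used covariate-dependent kernel metrics to reduce bias in off-policy evaluation.

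Overlap is a second difficulty. For a binary exposure, weak overlap was studied by Khan and Tamer (2010), Armstrong and Kolesár (2021) and Mou et al. (2023). For a continuous exposure, Kim and Wang (2026) gave kernel ridge regression rates and lower bounds that depend on an overlap constant. Yet the conditional density of the exposure is not bounded below even when $A$ and $W$ are jointly Gaussian and correlated. To our knowledge, neither an efficiency bound for $\theta_0$ nor the degree of overlap needed to estimate it at the one-dimensional rate has been determined.

### 1.2 Contribution and organization of the article

We make four contributions.

1. We show that estimating $\theta_0(a_0)$ is asymptotically exactly as hard as a univariate white noise problem, and we identify its noise level. The lower bound covers all estimators.
2. We identify the optimal smoothed parameter, which answers the question of Takatsu and Westling. It gives each unit its own bandwidth. Its one-step estimator yields the shortest equal-tailed intervals and the narrowest bands.
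3. We show when smoothing the pseudo-outcome is efficient. It is efficient if only $\theta_0$ is assumed smooth. If the outcome regression is smooth in the exposure, it is inefficient except in a degenerate case.
4. We find the minimax rate under weak overlap. The costs of smoothing and of weak overlap add when the bandwidth is common to all units, whereas the optimal estimator pays only the larger of the two.

Section 2 defines the setting and the estimator. Section 3 contains the main results, Section 4 evaluates them for a Gaussian exposure, and Section 5 concludes. Proofs are in the Supplementary Material that follows the references.

## 2 Proposed estimator

### 2.1 Notation and statistical setting

We observe $n$ independent copies of $O=(Y,A,W)$, where $Y\in[0,1]$, $A\in\mathbb R$, and $W$ takes values in an arbitrary measurable space. Their empirical distribution is $\mathbb P_n$. Under a distribution $P$, let $Q_P$ be the law of $W$ and $\pi_P(a\mid w)$ the conditional Lebesgue density of $A$. Let $\mu_P(a,w)$ and $\sigma_P^2(a,w)$ be the conditional mean and variance of $Y$. The subscript $0$ refers to a fixed distribution $P_0$.

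We fix a compact interval $I$, a nondegenerate compact interval $\mathcal A_0$ in its interior, and a point $a_0\in\mathcal A_0$. For $\beta>0$ and $k:=\lceil\beta\rceil-1$, we write
$$[g]_\beta:=\sup_{x\ne y}\frac{|g^{(k)}(x)-g^{(k)}(y)|}{|x-y|^{\beta-k}},$$
where the supremum is over the domain of $g$. We let $\mathcal G$ be the set of functions on $\mathbb R$ with $[g]_\beta\le1$. The norm and inner product of $L_2(\mathbb R)$ are $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$.

### 2.2 Parameter of interest and smoothness models

The target is $\theta_P(a):=\int\mu_P(a,w)\,dQ_P(w)$. For given $\beta$ and $L>0$ we consider two models, each with its own exponent $p$:

- the *conditional* model $\mathcal M_c$, in which $[\mu_P(\cdot,w)]_\beta\le L$ on $I$ for every $w$, with $p:=\beta/(\beta+1)$;
- the *marginal* model $\mathcal M_m\supset\mathcal M_c$, in which only $[\theta_P]_\beta\le L$ on $I$, with $p:=1$.

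Neither model restricts how the distribution depends on $w$. The smoothness assumption of Takatsu and Westling corresponds to $\mathcal M_m$ with $\beta=2$. The model $\mathcal M_c$ expresses the usual reason to believe that $\theta_P$ is smooth, namely that it is an average of smooth curves. We treat both models at once, and write $\mathcal M$ for the one under consideration.

Let $v_0:=\sigma_0^2/\pi_0$. The central quantities of the article are
$$V_0(a):=\big[E_0\{v_0(a,W)^p\}\big]^{1/p},\qquad c_0:=(v_0/V_0)^p,\qquad s_0:=(v_0/V_0)^{1-p}.\tag{1}$$
We suppress the argument $a_0$ when it is clear. We have $E_0c_0=1$ and $c_0s_0=v_0/V_0$. In $\mathcal M_c$ we have $c_0=s_0^\beta$, and in $\mathcal M_m$ we have $s_0=1$.

### 2.3 Local parameter and its efficient influence function

For a positive function $s$ of the covariates, let
$$\vartheta_P(x):=E_P\,\mu_P\{a_0+s(W)x,\,W\}.$$
This is the covariate-adjusted regression function of the rescaled exposure $(A-a_0)/s(W)$. Whatever $s$ is, $\vartheta_P(0)=\theta_P(a_0)$. We may therefore smooth $\vartheta_P$ in place of $\theta_P$.

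For a kernel $J$ and bandwidth $h$, the local parameter $\int J(u)\vartheta_P(hu)\,du$ has the usual doubly robust influence function. Up to centering it is
$$\phi_J(y,a,w):=J\Big(\frac{a-a_0}{hs(w)}\Big)\frac{y-\mu_P(a,w)}{hs(w)\,\pi_P(a\mid w)}+\int J(u)\,\mu_P\{a_0+hs(w)u,w\}\,du.\tag{2}$$
Under $P_0$ its variance is $h^{-1}\|J\|^2E_0(v_0/s)$ to first order. In $\mathcal M_c$ we have $[\vartheta_P]_\beta\le L\,E_Ps^\beta$, so all profiles with $E_Ps^\beta=1$ obey the same bias bound. The following lemma identifies the best of them.

**Lemma 1 (Optimal profile).** *Let $p=\beta/(\beta+1)$ and $V_0<\infty$. If $E_0s^\beta\le1$, then $E_0(v_0/s)\ge V_0$, with equality for $s=s_0$.*

Thus a unit that is unlikely to receive dose $a_0$ should be smoothed over a wider range of doses. Lemma 1 only optimizes within the family (2). Our main results show that no procedure of any kind does better.

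### 2.4 Rescaled one-step estimator

Let $\mu_n$, $\pi_n$, $\sigma_n^2$ and $V_n$ be estimators computed from an auxiliary sample. Setting aside $o(n)$ observations for this purpose does not change any constant below. For a sequence $\delta_n\to0$, we define
$$v_n(w):=\sup_{|a-a_0|\le\delta_n}\frac{\sigma_n^2(a,w)}{\pi_n(a\mid w)},\qquad c_n:=(v_n/V_n)^p,\qquad s_n:=(v_n/V_n)^{1-p}.$$
We trim the set $B_n:=\{w:h^\beta c_n(w)>\delta_n^{2\beta}\}$. For $w\notin B_n$, we let $\phi_{n,J}$ be (2) with $(\mu_n,\pi_n,s_n)$ in place of $(\mu_P,\pi_P,s)$. For $w\in B_n$, we set $\phi_{n,J}:=\mu_n(a_0,w)\int J$.

### 2.5 Kernel and bandwidth selection

Let $\kappa_\beta:=\sup\{g(0):g\in\mathcal G,\ \|g\|\le1\}$. For every $\beta>0$, this supremum is attained by a compactly supported function (Leonov, 1997, 1999). The dilations $g\mapsto t^\beta g(\cdot/t)$ preserve $\mathcal G$, so $g(0)\le\kappa_\beta\|g\|^{2\beta/(2\beta+1)}$ on $\mathcal G$. Hence some dilation $K$ of the extremal function maximizes $g(0)-\|g\|^2/2$ over $\mathcal G$. It satisfies
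$$K(0)=\kappa_\beta\|K\|^{2\beta/(2\beta+1)},\qquad \Big|\int Kg-g(0)\Big|\le\{K(0)-\|K\|^2\}\,[g]_\beta,\tag{3}$$
as we verify in Section D. For $\beta=1$, $K$ is the triangular kernel and $\kappa_1=(3/2)^{1/3}$.

For a critical value $z$ and a noise level $V$, we define a bandwidth and a half-width by
$$h_n(z,V):=\Big(\frac{z^2V}{nL^2\|K\|^2}\Big)^{\frac1{2\beta+1}},\qquad \rho_n(z,V):=LK(0)\,h_n(z,V)^\beta=\kappa_\beta L^{\frac1{2\beta+1}}\Big(\frac{z^2V}{n}\Big)^{\frac\beta{2\beta+1}}.\tag{4}$$
Our estimator is $\theta_n(a_0):=\mathbb P_n\phi_{n,K}$, computed with $h=h_n\{z,V_n(a_0)\}$.

## 3 Efficiency of the proposed methods

### 3.1 Pointwise efficiency bound

Let $\pi_*(w):=\inf_{a\in I}\pi_0(a\mid w)$. Our first two conditions concern $P_0$.

**(A1)** $P_0$ satisfies the smoothness constraint of $\mathcal M$ with a constant $L_0<L$. For every $w$, the functions $\pi_0(\cdot\mid w)$ and $\sigma_0^2(\cdot,w)$ are continuous and positive on $I$. The function $\sigma_0^2$ is bounded away from zero.

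**(A2)** $E_0\{\pi_*(W)^{-p}\}<\infty$.

Let $\mathcal N(\varepsilon)$ be the set of $P\in\mathcal M$ for which $|dQ_P/dQ_0-1|$, $|\pi_P/\pi_0-1|$, $|\mu_P-\mu_0|$ and $|\sigma_P^2-\sigma_0^2|$ are at most $\varepsilon$ for all $a\in I$ and all $w$. In statements about our estimator, the data come from a distribution $P\in\mathcal N(\varepsilon_n)$ that may change with $n$, where $\varepsilon_n\to0$ is arbitrary.

We condition on the auxiliary sample and treat the nuisance estimators as nonrandom. All conclusions under the next three conditions concern probabilities or bounded losses, so it is enough that the conditions hold in probability.

**(A3)** For some $C<\infty$, we have $\mu_n\in[0,1]$, $\sigma_n^2\in[1/C,1]$ and $\pi_0/\pi_n\in[1/C,C]$ on $I$. The function $\sup_{a\in I}\{|\mu_n-\mu_0|+|\sigma_n^2-\sigma_0^2|+|\pi_0/\pi_n-1|\}$ tends to zero in $Q_0$-probability, and $\sup_{\mathcal A_0}|V_n-V_0|\to0$.

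**(A4)** With $e_\mu^2:=E_P\sup_{a\in I}|\mu_n-\mu_P|^2$ and $e_\pi^2:=E_P\sup_{a\in I}|\pi_P/\pi_n-1|^2$, we have $e_\mu e_\pi=o(n^{-\beta/(2\beta+1)})$.

**(A5)** $\delta_n\to0$, $\delta_n\ge1/\log n$, and $\delta_n^{-2\beta}E_0[\pi_*^{-p}\,1\{\pi_*^{-p}>n^{\beta/(4\beta+2)}\}]\to0$.

Our benchmark is univariate regression without covariates. Let $\ell$ be bounded, continuous, nonnegative, even, and nondecreasing on $[0,\infty)$. Suppose we observe $dX(u)=g(u)\,du+dB(u)$ on $[-M,M]$, where $B$ is a Brownian motion. We define
$$\mathcal R_M(\ell):=\inf_T\sup_{g\in\mathcal G}E_g\,\ell\{T-g(0)\},\qquad \mathcal R(\ell):=\lim_{M\to\infty}\mathcal R_M(\ell).$$
The limit exists by monotonicity and depends only on $\beta$ and $\ell$. Estimators may be randomized.

**Theorem 1.** *Let $r_n:=L^{1/(2\beta+1)}\{V_0(a_0)/n\}^{\beta/(2\beta+1)}$.*

*(a) If (A1)–(A2) hold, then for every $\varepsilon>0$,*
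$$\liminf_{n\to\infty}\ \inf_{\tilde\theta_n}\ \sup_{P\in\mathcal N(\varepsilon)}E_P\,\ell\Big(\frac{\tilde\theta_n-\theta_P(a_0)}{r_n}\Big)\ge\mathcal R(\ell).$$

*(b) For every $\varepsilon>0$ there is an estimator $\tilde\theta_n$, built from $V_n$ and finitely many statistics $\mathbb P_n\phi_{n,J}$ by a rule depending only on $(n,\beta,L,\ell,\varepsilon)$, such that under (A1)–(A5),*
$$\limsup_{n\to\infty}E_P\,\ell\Big(\frac{\tilde\theta_n-\theta_P(a_0)}{r_n}\Big)\le\mathcal R(\ell)+\varepsilon.$$

Theorem 1 says that the covariates affect the difficulty of the problem only through the number $V_0(a_0)$. Part (a) is proved using only distributions with $(Q_P,\pi_P)=(Q_0,\pi_0)$. On that subfamily, the choices $(\mu_n,\pi_n,\sigma_n^2,V_n)=(\mu_0,\pi_0,\sigma_0^2,V_0)$ satisfy (A3)–(A4), so the local minimax risk there is exactly $\mathcal R(\ell)$. Part (b) adds that nothing is lost by estimating these quantities.

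The two models have the bounds
$$V_m=E_0(v_0),\qquad V_c=\big\{E_0(v_0^{\beta/(\beta+1)})\big\}^{(\beta+1)/\beta}.$$
The first is the conditional variance of the pseudo-outcome divided by the marginal density of $A$. It is the quantity in the limit theorems of Kennedy et al. (2017) and Takatsu and Westling (2022) when both nuisance estimators are consistent. By Jensen's inequality, $V_c<V_m$ unless $v_0(a_0,W)$ is almost surely constant. The bound $V_c$ can be finite when $V_m$ is infinite.

A linear smoother of the pseudo-outcome, with weights depending on $A$ alone, cannot exploit the smaller model. It has the same variance in both models. It also has the same worst-case smoothing bias, because perturbations of $\mu_P$ that do not depend on $w$ already produce the largest bias. In $\mathcal M_c$, such a smoother therefore needs at least $V_m/V_c$ times as many observations as the best smoother of the form (2). This applies to local linear and debiased local linear smoothing, even with known nuisance functions.

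We now discuss the conditions. Condition (A2) replaces the usual positivity bound by a moment, and Theorem 4 shows that its exponent is sharp. Condition (A3) asks only for consistency and for $\pi_n$ to be correct up to a bounded factor. Its last part holds if $V_n$ is the $L_p$ norm of $v_n$ under the empirical distribution of a growing independent sample of covariates, by dominated convergence and the uniform law of large numbers. Condition (A4) is the familiar product-rate condition, with the supremum over doses taken inside the expectation. Under (A2), condition (A5) holds whenever $\delta_n$ decreases slowly enough, and $\delta_n=1/\log n$ works if $\pi_*^{-1}$ has a moment of order greater than $p$.

### 3.2 Shortest confidence intervals

The constant $\mathcal R(\ell)$ is not explicit in general. For equal-tailed intervals, both the bound and the optimal procedure are explicit.

**Theorem 2.** *Let $\alpha\in(0,1)$, and let $z$ be the $1-\alpha/2$ quantile of the standard normal distribution.*

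*(a) If (A1)–(A5) hold, then the interval $\theta_n(a_0)\pm\rho_n\{z,V_n(a_0)\}$ misses $\theta_P(a_0)$ on each side with probability at most $\alpha/2+o(1)$.*

*(b) Let (A1)–(A2) hold and $\varepsilon>0$. Suppose that, uniformly over $\mathcal N(\varepsilon)$, an interval misses $\theta_P(a_0)$ on each side with probability at most $\alpha/2+o(1)$, and has length at most $2t\rho_n\{z,V_0(a_0)\}$ with probability tending to one. Then $t\ge1$.*

The optimal smoothed parameter is therefore the one with kernel $K$, profile $s_0$ and bandwidth (4). The interval does not undersmooth, and it allows for the worst-case bias, as in Donoho (1994a) and Armstrong and Kolesár (2018). It requires $L$, which honest intervals cannot learn from the data (Low, 1997). The profile $s_0$ does not depend on $L$.

### 3.3 Uniform inference

Let $z_n:=\{2\log n/(2\beta+1)\}^{1/2}$ and $\bar h:=(\log n/n)^{1/(2\beta+1)}$. Take an equally spaced grid on $\mathcal A_0$ with mesh of order $\bar h/\log n$. At each grid point $a$, compute $\theta_n(a)$ with $z=z_n$, and form the interval $\theta_n(a)\pm t\rho_n\{z_n,V_n(a)\}$. Our band is the envelope of all functions $g$ on $\mathcal A_0$ with $[g]_\beta\le L$ that pass through these intervals.

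**Theorem 3.** *(a) If (A1)–(A5) hold and $t>1$, then the band contains $\theta_P$ on $\mathcal A_0$ with probability tending to one. Its half-width at $a$ is at most $\{t+o(1)\}\rho_n\{z_n,V_0(a)\}$, uniformly in $a\in\mathcal A_0$.*

*(b) If (A1)–(A2) hold and $t<1$, then for every $\varepsilon>0$ and every nondegenerate interval $\mathcal A'\subseteq\mathcal A_0$,*
$$\inf_{\tilde\theta_n}\ \sup_{P\in\mathcal N(\varepsilon)}P\Big(\sup_{a\in\mathcal A'}\frac{|\tilde\theta_n(a)-\theta_P(a)|}{\rho_n\{z_n,V_0(a)\}}>t\Big)\longrightarrow1.$$

Applying part (b) to the center of a band shows that the width profile in part (a) cannot be improved. If a band is narrower by a fixed factor on any subinterval, then its worst-case coverage tends to zero.

### 3.4 Minimax rates under weak overlap

We now drop (A1)–(A5). Let $\pi^*(w):=\sup_{a\in I}\pi_0(a\mid w)$, which we assume finite, and let $\zeta:=p(1+1/\beta)$. For a function $f\ge0$, let $D_n(f)$ be the root in $(0,1]$ of
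$$D=E_0\min\big[1,\{nD^\zeta f(W)\}^{-p}\big].\tag{5}$$
The root exists and is unique because the right side is continuous, nonincreasing in $D$, and tends to one as $D\to0$.

**Theorem 4.** *There is a constant $C$, depending only on $(\beta,L,I,a_0)$, such that for every $n$, $Q_0$ and $\pi_0$,*
$$C^{-1}D_n(\pi^*)\le\inf_{\tilde\theta_n}\sup_P\big[E_P\{\tilde\theta_n-\theta_P(a_0)\}^2\big]^{1/2}\le C\,D_n(\pi_*),$$
*where the supremum is over $P\in\mathcal M$ with $(Q_P,\pi_P)=(Q_0,\pi_0)$. If $\pi^*/\pi_*$ is bounded, the two bounds have the same order. In that case, the rate $n^{-\beta/(2\beta+1)}$ is attainable if and only if $E_0(\pi_*^{-p})<\infty$.*

The upper bound is attained by a trimmed estimator of the form (2). If its weights use an estimator $\pi_n$ that is within a bounded factor of $\pi_0$, the bound increases by a constant factor and a multiple of $e_\mu e_\pi$.

Suppose that $\pi^*/\pi_*$ is bounded and $Q_0(\pi_*\le t)\asymp t^\gamma$ as $t\to0$, with $\gamma\ne p$. Then $E_0\min\{1,(t/\pi_*)^p\}\asymp t^{\min(\gamma,p)}$. Solving (5) gives the minimax rate $n^{-1/\nu}$, where
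$$\nu=\max\Big\{2+\frac1\beta,\ 1+\frac1\gamma\Big\}\ \text{ in }\mathcal M_c,\qquad \nu=\frac1\beta+\max\Big\{2,\ 1+\frac1\gamma\Big\}\ \text{ in }\mathcal M_m.\tag{6}$$
In the conditional model, weak overlap costs nothing in rate until it becomes the dominant difficulty, and from then on smoothing costs nothing. A common bandwidth cannot achieve this, however the sample is trimmed.

**Proposition 1.** *In the setting of (6), let $\gamma<1$. Consider the estimator $\mathbb P_n\phi_{n,J}$ with $s\equiv1$, the true density $\pi_0$, and any nonrandom $\mu_n\in[0,1]$, trimming set and bandwidth $h\le1$. Let $J$ be a fixed nonzero bounded kernel supported in $[-d,d]$, where $[a_0-d,a_0+d]\subseteq I$. Then the worst-case root mean squared error over the subfamily of $\mathcal M_c$ in Theorem 4 is at least a constant times $n^{-1/(1+1/\beta+1/\gamma)}$.*

## 4 Illustration with a Gaussian exposure

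Let $A=m(W)+\epsilon$, where $m(W)\sim N(0,R^2)$ and $\epsilon\sim N(0,1-R^2)$ is independent of $W$. Suppose $\sigma_0^2$ is constant. Condition (A2) holds exactly when $R^2<1/(1+p)$, and a Gaussian integral then gives
$$V_0(a)=\sigma_0^2\{2\pi(1-R^2)\}^{1/2}\Big\{\frac{1-R^2}{1-(1+p)R^2}\Big\}^{1/(2p)}\exp\Big[\frac{a^2}{2\{1-(1+p)R^2\}}\Big].$$
The table shows the ratio $V_m/V_c$ for $\beta=2$. It is the asymptotic factor by which a linear smoother of the pseudo-outcome must increase its sample size to match our interval in $\mathcal M_c$. The entries come from the formula, not from simulation.

| $R^2$ | $a_0=0$ | $a_0=1$ | $a_0=2$ |
|---|---|---|---|
| 0.2 | 1.01 | 1.09 | 1.41 |
| 0.3 | 1.03 | 1.32 | 2.79 |
| 0.4 | 1.11 | 3.03 | 60.9 |
| $[0.5,0.6)$ | $\infty$ | $\infty$ | $\infty$ |

Both $\pi_*$ and $\pi^*$ have lower tails $t^{\gamma+o(1)}$ with $\gamma=(1-R^2)/R^2$. By Theorem 4, the exponents in (6) hold up to a factor $n^{o(1)}$. In $\mathcal M_c$ the minimax rate is therefore
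$$n^{-\min\{\beta/(2\beta+1),\ 1-R^2\}+o(1)}.$$
For $\beta=2$ and $R^2=0.6$, the exponent is $2/5$ in $\mathcal M_c$ and $1/3$ in $\mathcal M_m$.

## 5 Concluding remarks

The efficiency bound for a dose-response curve depends on where smoothness is assumed. If only the averaged curve is smooth, the variance of the pseudo-outcome is the right benchmark. If the curves being averaged are smooth, the benchmark is a fractional moment, and it is attained by rescaling the exposure before smoothing.

Our results concern bounded outcomes, interior doses and known smoothness, and attainment requires the product-rate condition (A4). When (A2) fails, we obtain rates but not exact constants. Exact bounds in that regime, for integrated squared error, and under adaptation to $\beta$ remain to be found.

# Supplementary Material

We normalize the loss so that $\ell\le1$, and define $\omega(t):=\sup_x|\ell(tx)-\ell(x)|$. Since $\ell$ is bounded, continuous and monotone in $|x|$, we have $\omega(t)\to0$ as $t\to1$. Under (A1)–(A2), $V_0$ is continuous and positive by dominated convergence.

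## A Decomposition of the estimator

**Proof of Lemma 1.** Since $p/(1-p)=\beta$, Hölder's inequality gives
$$E_0v_0^p=E_0\{(v_0/s)^ps^p\}\le\{E_0(v_0/s)\}^p(E_0s^\beta)^{1-p}.$$
For $s=s_0$ we have $E_0s_0^\beta=1$ and $v_0/s_0=V_0c_0$, which gives equality. ∎

**Lemma 2.** *Let (A1)–(A5) hold, and let $J$ be bounded and supported in $[-M,M]$. Suppose that either $nh^{2\beta+1}\asymp1$ or $nh^{2\beta+1}\asymp\log n$. Then the following hold uniformly in $a_0\in\mathcal A_0$.*

*(i) There is a function $\vartheta_n$ on $[-Mh,Mh]$, not depending on $J$, with $\vartheta_n(0)=\theta_P(a_0)$ and $[\vartheta_n]_\beta\le L+o(1)$, such that $E_P\phi_{n,J}=\int J(u)\vartheta_n(hu)\,du+o(h^\beta)$.*

*(ii) $h\operatorname{Var}_P\phi_{n,J}\to V_0(a_0)\|J\|^2$.*

*(iii) $\sup|\phi_{n,J}|=o(h^{-\beta-1})$.*

**Proof.** By (A3), $c_n\le C\pi_*^{-p}$, where $C$ denotes a generic constant. Hence $B_n\subseteq\{\pi_*^{-p}>x_n\}$ with $x_n:=\delta_n^{2\beta}/(Ch^\beta)$, and $x_n$ eventually exceeds $n^{\beta/(4\beta+2)}$. Markov's inequality and (A5) give
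$$Q_P(B_n)\le2x_n^{-1}E_0[\pi_*^{-p}1\{\pi_*^{-p}>x_n\}]=o(h^\beta).$$

Outside $B_n$, we have $hs_n\le\delta_n^2$ in $\mathcal M_c$ and $hs_n=h$ in $\mathcal M_m$. For large $n$, therefore, every dose used in $\phi_{n,J}$ lies within $\delta_n$ of $a_0$. At these doses $1/\pi_n\le Cv_n$, so
$$\frac1{s_n\pi_n}\le Cc_n\le C\min\{\pi_*^{-p},\ \delta_n^{2\beta}h^{-\beta}\}.\tag{7}$$
The second term of (2) is bounded by $\int|J|$. This proves (iii).

For $w\notin B_n$, a change of variables gives
$$E_P(\phi_{n,J}\mid W=w)=\int J(u)\big[\mu_P+(\pi_P/\pi_n-1)(\mu_P-\mu_n)\big]\{a_0+hs_n(w)u,w\}\,du.\tag{8}$$
The product term contributes $O(e_\mu e_\pi)$ to the mean, by the Cauchy–Schwarz inequality. The set $B_n$ contributes an error $O\{Q_P(B_n)\}$. Both are $o(h^\beta)$.

In $\mathcal M_m$, (i) now holds with $\vartheta_n(x):=\theta_P(a_0+x)$. In $\mathcal M_c$, take
$$\vartheta_n(x):=E_P\,\mu_P\{a_0+1(W\notin B_n)s_n(W)x,\,W\}.$$
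The derivatives of $\mu_P(\cdot,w)$ up to order $k$ are bounded uniformly in $w$, since $\mu_P$ and its seminorm are bounded. We may thus differentiate under the expectation, and we find $[\vartheta_n]_\beta\le L\,E_Ps_n^\beta=L\,E_Pc_n$. By (A3) and the uniform continuity of $v_0(\cdot,w)$ on $I$, $\sup_{a_0}|c_n-c_0|\to0$ in $Q_0$-probability. Dominated convergence gives $E_Pc_n\to1$, which proves (i).

For (ii), $h$ times the second moment of the first term of $\phi_{n,J}$ equals
$$\int J(u)^2\,E_P\Big[1(W\notin B_n)\,\frac{\{\sigma_P^2+(\mu_P-\mu_n)^2\}\pi_P}{s_n\pi_n^2}\Big]du,$$
with the functions evaluated at the dose $a_0+hs_n(W)u$. By (7), the bracket is at most $C\pi_*^{-p}$. By (A1) and (A3), it converges in $Q_0$-probability to $v_0/s_0=V_0c_0$, uniformly in $a_0$ and $|u|\le M$. The display therefore converges to $V_0\|J\|^2$. The second term and the mean of $\phi_{n,J}$ are bounded, so they change $h\operatorname{Var}_P\phi_{n,J}$ by $O(h^{1/2})$. ∎

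## B The least favorable submodel

**Lemma 3.** *Let (A1)–(A2) hold and $\varepsilon\in(0,1)$. For all sufficiently small $\eta>0$ there are a distribution $P_*$ and a number $m\in[1-\varepsilon,1]$ with the following properties. For every compactly supported $g\in\mathcal G$, every $b$ with $|b-a_0|\le\eta/2$, and all small $h$, there is a function $x_{g,b}(O)=O(h^\beta)$ with $E_*(x_{g,b}\mid A,W)=0$, which vanishes unless $|A-b|=O(h)$, such that:*

*(i) The distribution $(1+x_{g,b})\,dP_*$ lies in $\mathcal N(\varepsilon)$, has design $(Q_0,\pi_0)$, and has parameter value $\theta_*(b)+mLh^\beta g(0)$ at $b$.*

*(ii) If points $b_j$ as above are separated by a sufficiently large multiple of $h$, then $(1+\sum_j\tau_jx_{g,b_j})\,dP_*$ lies in $\mathcal N(\varepsilon)$ for all signs $\tau_j$. Its parameter value at $b_j$ is $\theta_*(b_j)+\tau_jmLh^\beta g(0)$.*

*(iii) $E_*x_{g,b}^2\le(1+\varepsilon)L^2h^{2\beta+1}\|g\|^2/V_0(a_0)$. Moreover, as $h\to0$,*
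$$E_*(x_{g,a_0}x_{g',a_0})=L^2h^{2\beta+1}\{m\langle g,g'\rangle+o(1)\}/V_0(a_0).$$

**Proof.** Consider a conditional law of $Y$ with mean $\mu$ and variance $\sigma^2$ bounded below. For small $\Delta$, multiplying it by $1+\Delta(y-\mu)/\sigma^2$ gives a probability law. Its mean is $\mu+\Delta$, and its variance is $\sigma^2+O(|\Delta|)$. We call this operation a tilt by $\Delta$.

*The center.* Let $T(a):=a_0+\operatorname{sign}(a-a_0)(|a-a_0|-\eta)_+$. For a function $f$ on $I$, let $\bar f$ have $k$th derivative $f^{(k)}\circ T$ and the same lower derivatives as $f$ at $a_0$. Then $[\bar f]_\beta\le[f]_\beta$, and $\bar f^{(k)}$ is constant on $[a_0-\eta,a_0+\eta]$. Also $\bar f(a_0)=f(a_0)$ and $\sup_I|\bar f-f|\le C[f]_\beta\,\eta^{\beta-k}$.

We obtain $P_*$ by tilting $P_0$, for $a\in I$, by $\bar\mu_0(\cdot,w)-\mu_0(\cdot,w)$ in $\mathcal M_c$ and by $\bar\theta_0-\theta_0$ in $\mathcal M_m$. Then $\mu_*-\mu_0$ and $\sigma_*^2-\sigma_0^2$ are $O(\eta^{\beta-k})$, and $\sigma_*^2(a,w)\to\sigma_0^2(a_0,w)$ as $a\to a_0$.

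*The perturbation.* Let $G$ be the set of $w$ such that $\eta\le v_0(a_0,w)\le1/\eta$ and $v_0(a_0,w)\le(1+\varepsilon/2)v_0(a,w)$ for all $|a-a_0|\le\eta$. As $\eta\to0$, $G$ increases to the whole covariate space. Hence $m:=E_0(c_01_G)\ge1-\varepsilon$ for small $\eta$. With $c_0$ and $s_0$ evaluated at $a_0$, define
$$\Delta(a,w):=Lh^\beta c_0(w)1_G(w)\,g\Big(\frac{a-b}{hs_0(w)}\Big),\qquad x_{g,b}:=\Delta\,\frac{Y-\mu_*}{\sigma_*^2}.$$
On $G$, the functions $c_0$ and $s_0$ are bounded above and below. This gives the stated size and support of $x_{g,b}$, and $E_0\Delta(b,W)=mLh^\beta g(0)$.

*Smoothness.* In $\mathcal M_c$, let $F:=\mu_*(\cdot,w)$ and $D:=\Delta(\cdot,w)$. Then $[D]_\beta\le L$ because $c_0=s_0^\beta$. In $\mathcal M_m$, let $F:=\theta_*$ and $D:=E_0\Delta(\cdot,W)$. Then $[D]_\beta\le mL$ because $s_0=1$. In both cases $[F]_\beta\le L_0$ and $\sup|D^{(k)}|=O(h^{\beta-k})$.

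For a signed sum of such bumps, points in two different supports are a large multiple of $h$ apart. The bound on $\sup|D^{(k)}|$ then shows that the sum also has seminorm at most $L$. For small $h$, all supports lie within $3\eta/4$ of $a_0$.

Now consider the increment of $(F+D)^{(k)}$ between two points. If both are within $\eta$ of $a_0$, only $D$ contributes. If both are outside the support of $D$, only $F$ contributes. Otherwise the points are at least $\eta/4$ apart, and the contribution $O(h^{\beta-k})$ of $D$ is absorbed by the slack $L-L_0$. Hence $[F+D]_\beta\le L$, which proves (i) and (ii).

*Information.* A change of variables gives
$$E_*(x_{g,b}x_{g',b})=L^2h^{2\beta+1}E_0\Big[1_G\,c_0^2s_0\int g(u)g'(u)\,\frac{\pi_0}{\sigma_*^2}(b+hs_0u,W)\,du\Big].$$
On $G$, for small $\eta$, the ratio $\pi_0/\sigma_*^2$ is at most $(1+\varepsilon)/v_0(a_0,W)$. When $b=a_0$, it converges to $1/v_0(a_0,W)$. Since $c_0^2s_0/v_0=c_0/V_0$, part (iii) follows. ∎

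We will use the following consequence. Suppose $nL^2h^{2\beta+1}/V_0(a_0)=\lambda^2$ is fixed, and consider finitely many functions $g$. Under $P_*$, the log likelihood ratios are
$$\sum_i\log\{1+x_{g,a_0}(O_i)\}=\sum_ix_{g,a_0}(O_i)-\tfrac12\sum_ix_{g,a_0}(O_i)^2+o_P(1).$$
The summands are uniformly $o(1)$. By Lindeberg's theorem and (iii), the log likelihood ratios converge jointly in law to
$$\lambda m^{1/2}\int g\,dB-\tfrac12\lambda^2m\|g\|^2.\tag{9}$$
These are the log likelihood ratios of the white noise model with signal $\lambda m^{1/2}g$.

## C Proof of Theorems

Since $\mathcal N(\varepsilon)$ increases with $\varepsilon$, we may take $\varepsilon$ as small as we like in the lower bounds. Lemmas 4 and 5 are proved in Section D.

**Proof of Theorem 1(a).** By Lemma 5, there is a prior $\Pi$ on finitely many compactly supported members of $\mathcal G$ whose white noise Bayes risk is at least $\mathcal R(\ell)-\varepsilon$. Apply Lemma 3 with $b=a_0$ and $\lambda=1$, so that $Lh^\beta=r_n$. Let $\Lambda_g$ be the likelihood ratio of the distribution indexed by $g$ to $P_*$. The minimax risk is at least the Bayes risk
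$$E_*\inf_t\sum_g\Pi(g)\,\Lambda_g\,\ell\{t-mg(0)\}.$$
The integrand is a nonnegative continuous function of the vector $(\Lambda_g)$. By (9), the limit inferior is at least the Bayes risk for estimating $mg(0)$ from white noise with signal $m^{1/2}g$. That experiment is no more informative than the one with signal $g$. The limit inferior is therefore at least $\mathcal R(\ell)-\varepsilon-\omega(m)$. Let $\varepsilon\to0$. ∎

**Proof of Theorem 1(b).** Fix $\eta>0$. Choose $M$ and an estimator $T$ for the white noise model on $[-M,M]$ whose maximal risk is at most $\mathcal R(\ell)+\eta$. Let $\mathcal E$ be the space of piecewise polynomials of degree at most $k$ on a partition of $[-M,M]$. By Taylor's theorem, we can take the partition so fine that every $g\in\mathcal G$ is within $\eta$ of $\mathcal E$ in $L_2[-M,M]$. Let $J_1,\dots,J_N$ be an orthonormal basis of $\mathcal E$.

Set $h:=\{V_n/(nL^2)\}^{1/(2\beta+1)}$, $\hat r:=Lh^\beta$, and $X_j:=\mathbb P_n\phi_{n,J_j}/\hat r$. By Lemma 2(i), the function $u\mapsto\vartheta_n(hu)/\hat r$ has seminorm at most $1+o(1)$. Shrink its Taylor remainder at zero by a factor $1-o(1)$, and extend it to $\mathbb R$ by its Taylor polynomials at $\pm M$. This gives $g_n\in\mathcal G$ with
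$$g_n(0)=\theta_P(a_0)/\hat r,\qquad E_PX_j=\langle J_j,g_n\rangle+o(1).$$
The map $J\mapsto\phi_{n,J}$ is linear. Lemma 2(ii)–(iii), Lindeberg's theorem and the Cramér–Wold device therefore show that $(X_j-\langle J_j,g_n\rangle)_j$ converges in law to $N(0,I_N)$.

Add independent $N(0,\xi^2I_N)$ noise to $(X_j)$. The density of the centered vector then converges pointwise to that of $N\{0,(1+\xi^2)I_N\}$, and so the convergence holds in total variation. Choose $\xi$ so small that this law is within $\eta$ of $N(0,I_N)$ in total variation.

Use the perturbed $X_j$ as the coordinates in $\mathcal E$ of an observation $Z$, and complete it with independent pure white noise on the orthogonal complement of $\mathcal E$. The law of $Z$ is within $\eta+o(1)$ of white noise whose signal is the projection of $g_n$ onto $\mathcal E$. It is therefore within $2\eta+o(1)$ of white noise with signal $g_n$. Since $\hat r/r_n\to1$, the estimator $\hat r\,T(Z)$ has risk at most $\mathcal R(\ell)+3\eta+o(1)$. Take $\eta=\varepsilon/3$. ∎

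**Proof of Theorem 2(a).** By Lemma 2(i) and (3),
$$|E_P\theta_n(a_0)-\theta_P(a_0)|\le Lh^\beta\{K(0)-\|K\|^2+o(1)\}.\tag{10}$$
By Lemma 2(ii) and (4), the standard deviation of $\theta_n(a_0)$ satisfies
$$z\cdot\operatorname{sd}\{\theta_n(a_0)\}=Lh^\beta\{\|K\|^2+o(1)\}.\tag{11}$$
The leading terms of (10) and (11) sum to $LK(0)h^\beta$, which is the half-width of the interval. Lemma 2(iii) gives Lindeberg's condition, so each side is missed with probability at most $\Phi(-z)+o(1)=\alpha/2+o(1)$. ∎

**Proof of Theorem 2(b).** Suppose $t<1$. Choose $z'\in(0,z)$ and $\varepsilon$ such that $(1-\varepsilon)\rho_n(z',V_0)>t\rho_n(z,V_0)$. Apply Lemma 3 with $g=\pm K$, $b=a_0$ and $h=h_n(z',V_0)$. The two distributions have parameter values $\theta_\pm:=\theta_*(a_0)\pm m\rho_n(z',V_0)$. By (9), the limiting experiment is $N(\pm m^{1/2}z',1)$. The two error probabilities of any test therefore sum to at least $2\Phi(-z')-o(1)$, and $2\Phi(-z')>\alpha$.

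Now consider the test that decides for $\theta_+$ when the upper confidence limit is at least $\theta_+$. Under $\theta_+$, it errs with probability at most $\alpha/2+o(1)$. With probability tending to one, the interval is shorter than $\theta_+-\theta_-$. Under $\theta_-$, an error then forces the lower limit to exceed $\theta_-$, which has probability at most $\alpha/2+o(1)$. This is a contradiction. ∎

**Proof of Theorem 3(a).** Displays (10) and (11) hold with $z=z_n$, uniformly over the grid. Missing $\theta_P(a)$ at a grid point thus requires a deviation from the mean of at least $\{t-o(1)\}z_n$ standard deviations. This deviation is of order $h^\beta$. By Lemma 2(ii)–(iii), the range term in Bernstein's inequality is negligible relative to the variance term. The probability of a miss is therefore at most
$$2\exp[-\{t^2-o(1)\}z_n^2/2]=n^{-\{t^2-o(1)\}/(2\beta+1)}.$$
The grid has $n^{1/(2\beta+1)+o(1)}$ points, so all intervals cover with probability tending to one. Since $[\theta_P]_\beta\le L$ in both models, $\theta_P$ then lies in the band.

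To bound the width, let $d$ be the difference of two functions admitted to the envelope. Then $[d]_\beta\le2L$, and $|d|\le2t\rho_n\{z_n,V_n(\cdot)\}=O(\bar h^\beta)$ on the grid. Fix $a\in\mathcal A_0$, let $a'$ be the nearest grid point, and let $q$ be the Taylor polynomial of $d$ of degree $k$ at $a'$.

There are $k+1$ grid points within $\bar h$ of $a'$ whose mutual distances are of order $\bar h$. At these points $q=O(\bar h^\beta)$. By Lagrange interpolation, $q'=O(\bar h^{\beta-1})$ within $\bar h$ of $a'$. Hence
$$|d(a)-d(a')|\le|q(a)-q(a')|+O(|a-a'|^\beta)=o(\bar h^\beta).$$
The claim follows from the continuity of $V_0$ and the uniform convergence of $V_n$. ∎

**Proof of Theorem 3(b).** Take $a_0$ in the interior of $\mathcal A'$. In Lemma 3, take $\eta$ so small that $[a_0-\eta,a_0+\eta]\subseteq\mathcal A'$ and $V_0\le(1+\varepsilon)V_0(a_0)$ on this interval. Let $z:=(1-2\varepsilon)z_n$ and $h:=h_n\{z,V_0(a_0)\}$. Choose $N\asymp1/h$ points $b_j$ as in Lemma 3(ii), so that $\log N=\{1+o(1)\}z_n^2/2$. Put $x_j:=x_{K,b_j}$, and give the signs $\tau_j$ the uniform prior.

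The parameter at $b_j$ is $\theta_*(b_j)+\tau_jm\rho_n\{z,V_0(a_0)\}$. For small $\varepsilon$, we have $m\rho_n\{z,V_0(a_0)\}>t\rho_n\{z_n,V_0(b_j)\}$ for every $j$. An estimator whose normalized error is at most $t$ therefore recovers all the signs. We show that the probability of doing so tends to zero.

Let $\Lambda_j^\pm:=\prod_i\{1\pm x_j(O_i)\}$. The functions $x_j$ have disjoint supports in $A$, so the likelihood ratio of $\tau$ to $P_*$ is $\prod_j\Lambda_j^{\tau_j}$. Given the design $\mathcal D:=(A_i,W_i)_{i\le n}$, the pairs $(\Lambda_j^+,\Lambda_j^-)$ are independent under $P_*$, and each $\Lambda_j^\pm$ has mean one. The probability of recovery is thus at most
$$E_*\prod_j\tfrac12\max(\Lambda_j^+,\Lambda_j^-)=E_*\prod_j(1-e_j),\qquad e_j:=\tfrac12E_*\{\min(\Lambda_j^+,\Lambda_j^-)\mid\mathcal D\}.$$

By Lemma 3(iii), $nE_*x_j^2\le(1+\varepsilon)z^2$. Let $F_j$ be the event that $|\sum_ix_j(O_i)|\le z^{3/2}$ and $\sum_ix_j(O_i)^2\le(1+2\varepsilon)z^2$. By Chebyshev's inequality and $x_j=O(h^\beta)$, we have $P_*(F_j)\to1$ uniformly in $j$. On $F_j$, for large $n$, both $\log\Lambda_j^+$ and $\log\Lambda_j^-$ are at least $-(1+3\varepsilon)z^2/2$. Hence
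$$\sum_je_j\ge\tfrac12e^{-(1+3\varepsilon)z^2/2}\sum_jP_*(F_j\mid\mathcal D)=\tfrac12e^{-(1+3\varepsilon)z^2/2}\,N\{1-o_P(1)\}.$$
For small $\varepsilon$ we have $(1+3\varepsilon)(1-2\varepsilon)^2<1$, so the right side diverges. Since $\prod_j(1-e_j)\le\exp(-\sum_je_j)$, the probability of recovery tends to zero. ∎

**Proof of Theorem 4.** For $f\in\{\pi_*,\pi^*\}$, let $D:=D_n(f)$ and $u(w):=\min[1,\{nD^\zeta f(w)\}^{-p}]$, so that $E_0u=D$. Let $H:=u^{1/\beta}$ in $\mathcal M_c$ and $H:=D^{1/\beta}$ in $\mathcal M_m$. In both models $H\le1$ and
$$nD\,f\,u\,H\le1,\quad\text{with equality where }u<1.\tag{12}$$
Choose $d>0$ with $[a_0-d,a_0+d]\subseteq I$.

*Lower bound.* Take $f=\pi^*$ and a smooth function $g$ supported in $[-d,d]$ with $g(0)=1$. Compare Bernoulli outcomes with regression functions
$$\tfrac12\qquad\text{and}\qquad\tfrac12+\epsilon\,u(w)\,g\{(a-a_0)/H(w)\}.$$
For a small constant $\epsilon$, the second is in $\mathcal M$, because $u=H^\beta$ in $\mathcal M_c$ and $E_0u=H^\beta$ in $\mathcal M_m$. The parameter values differ by $\epsilon D$. By (12), the $\chi^2$ divergence for one observation is at most
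$$4\epsilon^2\|g\|^2E_0(\pi^*u^2H)\le4\epsilon^2\|g\|^2/n.$$
Le Cam's two-point bound gives the claim.

*Upper bound.* Take $f=\pi_*$. Let $J$ be a bounded kernel supported in $[-d,d]$ with integral one and vanishing moments of orders $1,\dots,k$. Use (2) with $hs=H$, the density $\pi_0$ and any $\mu_n\in[0,1]$, and trim the set $B:=\{u=1\}$. Then $Q_0(B)\le D$. By (8) and Taylor's theorem, the bias is at most a constant times $E_0H^\beta+Q_0(B)\le2D$.

By (12), the variance is at most a constant times
$$n^{-1}E_0\{1(u<1)/(\pi_*H)\}+n^{-1}\le D^2+n^{-1}.$$
Since $\pi_*\le1/|I|$ and $1+\zeta p=p(2+1/\beta)$, equation (5) gives $D\gtrsim n^{-\beta/(2\beta+1)}$. The term $n^{-1}$ is therefore absorbed. If $\pi_n$ replaces $\pi_0$ in the weights, (8) adds $O(e_\mu e_\pi)$ to the bias, and the variance bound changes by a constant factor.

*The criterion.* For $C\ge1$, monotonicity in (5) gives $C^{-p}D_n(f)\le D_n(Cf)\le D_n(f)$. The two bounds thus have the same order when $\pi^*/\pi_*$ is bounded. For $D=D_n(\pi_*)$, equation (5) can be rewritten as
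$$(nD^{2+1/\beta})^p=E_0\min\{(nD^\zeta)^p,\ \pi_*^{-p}\}.$$
We have $nD^\zeta\to\infty$, since $D\gtrsim n^{-\beta/(2\beta+1)}$ and $\zeta<2+1/\beta$. The right side therefore converges to $E_0\pi_*^{-p}$, whether this is finite or not. ∎

**Proof of Proposition 1.** Let $B$ be the trimming set and $e$ the worst-case root mean squared error. We may assume that $e$ is small. Take Bernoulli outcomes with $\mu_P=\frac12\pm f(a)$. By (8), half the difference between the two biases is
$$Q_0(B^c)\int J(u)f(a_0+hu)\,du-f(a_0),$$
so this quantity is at most $e$ in absolute value.

For the constant $f\equiv1/4$, this gives $|Q_0(B^c)\int J-1|\le4e$. Replacing $f$ by $1_B(w)/4$, which is also allowed in $\mathcal M_c$, leaves the mean of the estimator unchanged and gives $Q_0(B)\le4e$. Next take $f=\epsilon h^\beta g\{(a-a_0)/h\}$, where $g$ is smooth and compactly supported with $g(0)=0$ and $\int Jg\ne0$. This gives $h^\beta\lesssim e$.

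At $\mu_P=1/2$, the variance is at least a constant times $(nh)^{-1}E_0(1_{B^c}/\pi^*)$. Choose $t\asymp e^{1/\gamma}$ with $Q_0(\pi^*\le t)\ge8e$. Then $E_0(1_{B^c}/\pi^*)\ge4e/t$. Hence $e^2\gtrsim n^{-1}e^{1-1/\gamma-1/\beta}$, which is the claim. ∎

## D Lemmas on the white noise model

The lower bound in Theorem 1 needs nearly least favorable priors on compactly supported functions, since only these can be rescaled separately for each unit. We first record two ways to modify a Hölder function. Let $\chi$ be smooth, with $0\le\chi\le1$, $\chi(0)=1$, and compact support in $(-1,1)$. Write $\chi_M:=\chi(\cdot/M)$.

**Lemma 4.** *Let $\epsilon>0$.*

*(a) Every $g$ on $[-M,M]$ with $[g]_\beta<\infty$ has a compactly supported extension to $\mathbb R$ with seminorm at most $[g]_\beta+\epsilon$. Outside $[-M,M]$, the extension depends on $g$ only through its derivatives of orders $0,\dots,k$ at $\pm M$.*

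*(b) There is $\epsilon'>0$, not depending on $M$, such that if $g_1,g_2\in\mathcal G$ and $\sup_{[-M,M]}|g_1-g_2|\le\epsilon'M^\beta$, then $[g_2+\chi_M(g_1-g_2)]_\beta\le1+\epsilon$.*

**Proof.** (a) Extend $g$ by its Taylor polynomials at $\pm M$. This does not increase the seminorm. Multiply the result by $\chi_0(\cdot/N)$, where $N>M$ and $\chi_0$ is smooth, equal to one on $[-1,1]$, and zero outside $[-2,2]$. On each half-line, this subtracts a function of the form $N^kf_N(\cdot/N)$ with $[f_N]_\beta$ bounded in $N$. The seminorm therefore increases by $O(N^{k-\beta})$, which tends to zero as $N\to\infty$.

(b) By dilation we may take $M=1$. Let $d:=g_1-g_2$. Since $[d]_\beta\le2$, the Arzelà–Ascoli theorem shows that the derivatives $d^{(j)}$, $j\le k$, tend to zero uniformly on $[-1,1]$ as $\epsilon'\to0$. The $k$th derivative of $g_2+\chi d$ is
$$\chi g_1^{(k)}+(1-\chi)g_2^{(k)}+\sum_{j<k}\binom kj\chi^{(k-j)}d^{(j)}.$$
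The last sum is supported in $[-1,1]$ and has Lipschitz constant $o(1)$.

Consider the increment of the first two terms between points $u$ and $u'$. If both points lie outside $[-1,1]$, it is an increment of $g_2^{(k)}$. Otherwise, let $u'\in[-1,1]$. The increment is then a convex combination of the increments of $g_1^{(k)}$ and $g_2^{(k)}$, with weights $\chi(u)$ and $1-\chi(u)$, plus $\{\chi(u)-\chi(u')\}d^{(k)}(u')$. In both cases it is at most $\{1+o(1)\}|u-u'|^{\beta-k}$. ∎

**Proof of (3).** The first identity holds because $K$ is a dilation of the extremal function. The set $\mathcal G\cap L_2$ is convex, and $K$ maximizes the concave functional $g(0)-\|g\|^2/2$ over it. The first-order condition is $g(0)-K(0)\le\langle K,g-K\rangle$, that is,
$$g(0)-\int Kg\le K(0)-\|K\|^2\qquad\text{for all }g\in\mathcal G\cap L_2.$$
Since $K$ has compact support, Lemma 4(a) and homogeneity extend this to every $g$ with finite seminorm, with the right side multiplied by $[g]_\beta$. Applying it to $-g$ completes the proof. ∎

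**Lemma 5.** *For every $\varepsilon>0$, there is a prior on finitely many compactly supported members of $\mathcal G$ whose Bayes risk for estimating $g(0)$, from white noise on $\mathbb R$ with signal $g$, is at least $\mathcal R(\ell)-\varepsilon$.*

**Proof.** Fix a small $\lambda>0$, and take $\epsilon'$ from Lemma 4(b) with $\epsilon=\lambda$. In addition to $X$, suppose we observe an independent process $dX'=\lambda g\,du+dB'$ on $[-M,M]$. We will use this weak side information to localize a least favorable prior.

*A preliminary estimator.* Under the map $g\mapsto M^{-\beta}g(M\,\cdot)$, the process $X'$ becomes an observation on $[-1,1]$ with noise level $(\lambda M^{\beta+1/2})^{-1}$. As the noise level tends to zero, piecewise polynomial least squares is consistent in the supremum norm, uniformly over $\mathcal G$. We may replace this estimator by a nearly closest member of a countable dense subset of $\mathcal G$. For large $M$, we thus obtain $\hat g=\hat g(X')\in\mathcal G$ such that the event
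$$F:=\Big\{\sup_{[-M,M]}|\hat g-g|\le\epsilon'M^\beta\Big\}$$
has probability at least $1-\lambda$ for every $g\in\mathcal G$. Fix such an $M$.

*A prior for the joint experiment.* The pair $(X,X')$ is equivalent to one observation with signal $(1+\lambda^2)^{1/2}g$. Let $b^{2\beta+1}=1+\lambda^2$. The dilation $g\mapsto b^\beta g(\cdot/b)$ turns this into the original experiment on $[-bM,bM]$, with the target multiplied by $b^\beta$. The minimax risk from $(X,X')$ is therefore at least $\mathcal R(\ell)-\omega(b^{-\beta})$.

This experiment is dominated, and the loss is continuous on the compactified action space $[-\infty,\infty]$. By the minimax theorem (Le Cam, 1986, Chapter 2), the minimax risk is the supremum of the Bayes risks over finitely supported priors. Choose such a prior with Bayes risk at least $\mathcal R(\ell)-\omega(b^{-\beta})-\lambda$, and draw $g$ from it.

*Localization.* Define $\tilde g:=\hat g+\chi_M(g-\hat g)$ on $F$, and $\tilde g:=\hat g$ otherwise. By Lemma 4(b), $[\tilde g]_\beta\le1+\lambda$. With an independent Brownian motion $B''$, let
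$$d\tilde X:=\chi_M\,dX+(1-\chi_M)\hat g\,du+(1-\chi_M^2)^{1/2}\,dB''.$$
This process can be computed from $(X,X',B'')$. The event $F$ depends only on $(g,X')$. On $F$, and given $(g,X')$, the process $\tilde X$ is white noise with signal $\tilde g$, and $\tilde g(0)=g(0)$.

Apply to $\tilde X$ the Bayes rule for the conditional law of $\tilde g$ given $X'$. This is an estimator of $g(0)$ in the joint experiment. Its risk exceeds the average Bayes risk of these conditional laws by at most $P(F^c)\le\lambda$. Some conditional law therefore has Bayes risk at least $\mathcal R(\ell)-\omega(b^{-\beta})-2\lambda$. It is supported on finitely many functions, all of which equal $\hat g$ near $\pm M$ and beyond.

*Compact support.* By Lemma 4(a), these functions have a common compactly supported continuation outside $[-M,M]$, with seminorm at most $1+2\lambda$. Using this continuation changes neither their differences nor their values at zero, so the Bayes risk is unchanged.

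Finally, let $b_1^{\beta+1/2}=1+2\lambda$, and apply the map $g\mapsto b_1^{-1/2}g(\cdot/b_1)$. It sends the functions into $\mathcal G$, preserves their $L_2$ distances, and multiplies their values at zero by $b_1^{-1/2}$. The Bayes risk therefore changes by at most $\omega(b_1^{-1/2})$. All the losses incurred tend to zero with $\lambda$, which proves the lemma. ∎
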